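\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\LA}{L^{\mathrm A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylemma}[mythm]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\title[Small smooth potentials over the skew-shift]{Localization for skew-shift Schr\"odinger operators with arbitrarily small smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every strongly Diophantine frequency, the skew-shift on $\T^2$ carries potentials of arbitrarily small Gevrey norm with positive Lyapunov exponent at all energies, Anderson localization for almost every phase, and power-logarithmic transport bounds for every phase. The potentials are Gaussian trigonometric polynomials. Their Lyapunov exponent equals that of the Anderson model up to a factor $1+o(1)$, uniformly on the spectrum, down to couplings that are stretched-exponentially small in the degree.
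\end{abstract}

\maketitle

\section{Introduction}

In one dimension an i.i.d.\ random potential produces Anderson localization, however weak it is. A small smooth quasiperiodic potential with Diophantine frequencies does the opposite: the spectrum is purely absolutely continuous \cite{DS75,Eli92,Cai21}. Between the two lie the operators on $\ell^2(\Z)$
\begin{equation}\label{H}
(H_p\psi)_k=\psi_{k+1}+\psi_{k-1}+\lambda V(T^kp)\psi_k,\qquad T(x,y)=(x+y,\,y+\omega),
\end{equation}
where $p=(x,y)\in\T^2$. The skew-shift $T$ has zero entropy and is not even weakly mixing. Nevertheless these operators are expected to behave like random ones. For $V=\cos 2\pi x$ and typical $\omega$, it is conjectured that for every $\lambda\neq0$ the Lyapunov exponent is positive at all energies and localization holds \cite{GF88}, \cite[Chapter 15]{Bou05}. See \cite{DS26} for a recent account.

For smooth $V$, the results that cover all energies concern potentials that are not small. These include Herman's bound \cite{Her83}, the localization theorem of Bourgain, Goldstein and Schlag \cite{BGS01}, and the phase-stable power-logarithmic transport bounds of Jitomirskaya and Powell \cite{JP21}. Each has a counterpart for the shift, so none of them detects the expected difference between the two dynamics.

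At small coupling, Bourgain obtained positive exponents for most energies \cite{Bou00} and some point spectrum \cite{Bou02}, for frequencies chosen in terms of $\lambda$. Kr\"uger obtained positivity for most energies on tori of high dimension \cite{Kru09}, and at one energy for a special potential \cite{Kru12}. Han, Lemm and Schlag gave finite-size conditions and second order evidence for the cosine \cite{HLS20a,HLS20b}. Very recently, localization at all couplings was proved for the tangent by Shi and Wen \cite{SW26} and for monotone Lipschitz functions by Jian, Shi and Yan \cite{JSY26}. These two papers use monotonicity, which forces a pole or a jump.

A basic question has thus remained open. Does the Diophantine skew-shift have a KAM regime, that is, does smallness of the potential in a smooth norm prevent complete localization? We show that it does not.

We turn to the statements. Write $\|\cdot\|$ for the distance to $\Z$, and assume throughout that for some $c_0>0$
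\begin{equation}\label{SDC}
\|k\omega\|\ge \frac{c_0}{|k|\ln^2(2|k|)}\qquad\text{for all }k\ne0.
\end{equation}
This holds for almost every $\omega$ and for the golden mean. Let $L(\lambda,E)$ be the Lyapunov exponent of \eqref{H}. The time-averaged moments and the logarithmic transport exponent of \cite{JP21} are
\begin{gather*}
\langle|X|^m(t)\rangle=\sum_k(1+|k|)^m\,\frac1t\int_0^\infty e^{-2s/t}\sum_{j=0,1}|\langle e^{-isH_p}\delta_j,\delta_k\rangle|^2\,ds,\\
\beta^+_{\ln}(m)=\limsup_{t\to\infty}\frac{\ln\langle|X|^m(t)\rangle}{m\ln\ln t}.
\end{gather*}
We measure potentials in the Gevrey norm $\|V\|_\sigma=\sum_{k\in\Z^2}|\hat V(k)|e^{|k|^{1/\sigma}}$, which controls every $C^r$ norm.

\begin{mythm}\label{small}
There are absolute constants $\sigma$ and $C$ with the following property. For every $\omega$ satisfying \eqref{SDC} and every $\epsilon>0$ there is a real trigonometric polynomial $V$ with $\|V\|_\sigma<\epsilon$ such that, for $\lambda=1$,
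\begin{enumerate}
\item $\inf_{E\in\R}L(1,E)>0$;
\item for every $x$ and almost every $y$, $H_{(x,y)}$ has pure point spectrum with exponentially decaying eigenfunctions;
\item $\beta^+_{\ln}(m)\le C$ for every phase and every $m>0$.
\end{enumerate}
\end{mythm}

This follows from a quantitative form of the statement that the skew-shift imitates a random potential. Let $\mathcal P$ be the set of primes up to $M$, and put
\begin{equation}\label{V}
\begin{split}
V(x,y)=\frac1{\sqrt{|\mathcal P|M^9}}\sum_{q\in\mathcal P}\sum_{l=0}^{M^9-1}\big(&a_{q,l}\cos2\pi(M^3qx+ly)\\
&+a'_{q,l}\sin2\pi(M^3qx+ly)\big),
\end{split}
\end{equation}
with independent standard Gaussian coefficients. Thus $\E V(p)^2=1$. The coefficients are drawn once, and after that the potential is deterministic. Let $\LA(\lambda,E)$ be the Lyapunov exponent of the Anderson model with potential $\lambda\xi_k$, where the $\xi_k$ are independent standard Gaussians.

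\begin{mythm}\label{main}
There are absolute constants $b\in\mathbb N$ and $c>0$ with the following property. Let $\omega$ satisfy \eqref{SDC}, let $\Lambda\ge\Lambda_0(c_0)$ be a power of $2$, and let $V$ be given by \eqref{V} with $M=\Lambda^b$. With probability at least $1-e^{-\Lambda}$, the following hold simultaneously for all $\lambda\in[e^{-\Lambda},1]$.
\begin{enumerate}
\item The spectrum lies in $I_\lambda=\{E:|E|\le2+\Lambda^3\lambda^{4/3}\}$, and
\[
\left|\frac{L(\lambda,E)}{\LA(\lambda,E)}-1\right|\le\frac1\Lambda\qquad\text{for every }E\in I_\lambda.
\]
\item $L(\lambda,E)\ge c\lambda^2$ for every $E\in\R$.
\end{enumerate}
\end{mythm}

\begin{mythm}\label{loc}
The event in Theorem \ref{main} can be chosen so that, on it, conclusions (2) and (3) of Theorem \ref{small} hold for every $\lambda\in[e^{-\Lambda},1]$.
\end{mythm}

\begin{Remark}
No energy is excluded. The weak-disorder behavior of the Anderson model \cite{PF92} is reproduced in the bulk, at the band center and at the band edges. The localization length can be of order $e^{2\Lambda}$, although $V$ has only a power of $\Lambda$ many coefficients.
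\end{Remark}

\begin{Remark}
Over a Diophantine shift of $\T^2$, the same $V$ gives purely absolutely continuous spectrum as soon as $\lambda$ is below a fixed negative power of $\Lambda$, by \cite{Cai21}.
\end{Remark}

\begin{Remark}
We do not prove the conjecture for the cosine, nor its analogue for any one fixed smooth $V$ as $\lambda\to0$. Our $V$ depends on both variables, and its degree grows like a power of $\ln(1/\lambda)$. We have not optimized $\sigma$, and the analytic case $\sigma=1$ of Theorem \ref{small} remains open.
\end{Remark}

The arithmetic input is Lemma \ref{cov}. It says that the sums $\sum_{k\in J}e^{i\alpha k}V(T^kp)$ have nearly the covariances of white noise, for all $\alpha$ and on exponentially long intervals. For a single $x$-harmonic this fails, because modulating a quadratic phase can have the same effect as translating it in time. With the harmonics $M^3q$, all primes $q$ for which this happens divide one integer, so there are few of them.

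We then couple the transfer matrices to those of the Anderson model. The coupling has only polynomial accuracy in $\Lambda$, which suffices at a slightly complex energy. To reach every real energy we must exclude eigenvalues that stay extremely close to $E$ as $x$ varies. We do this with a joint Wegner estimate at five nearby phases. Five conditions are enough to pay for a union bound over the four parameters $(\lambda,E,x,y)$. The result is a large deviation estimate at one scale, which starts an induction of the type used in \cite{BGS01}.

Section \ref{prelim} collects notation and tools. Section \ref{seccov} contains the covariance estimate and Section \ref{tech} the deterministic estimates on transfer matrices. Section \ref{anderson} treats the Anderson model, and Section \ref{initial} the initial scale. Theorem \ref{main} is proved in Section \ref{secldt}, and Theorems \ref{loc} and \ref{small} in Section \ref{secloc}.

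\section{Preliminaries}\label{prelim}

\subsection{Schr\"odinger operators and transfer matrices}
For a sequence $v$ and an interval $J\subset\Z$, let $H_J$ be the Dirichlet restriction of the operator with potential $\lambda v$, where $0<\lambda\le1$. Set
\[
P_J(z)=\det(z-H_J),\qquad A_J(z)=\prod_{k=\max J}^{\min J}\begin{pmatrix}z-\lambda v_k&-1\\1&0\end{pmatrix}.
\]
A subscript $N$ stands for $J=[1,N]$. For $v_k=V(T^kp)$ we write
\[
u_N(p)=\frac1N\ln\|A_N(p,E)\|,\qquad L_N=\int_{\T^2}u_N,\qquad L=\lim L_N.
\]
We often suppress $\lambda$. Both $L$ and $\LA$ obey the Thouless formula: they are the logarithmic potentials of the corresponding density of states measures \cite{CL90}.

Up to sign, the entries of $A_N$ are $P_{[1,N]}$, $P_{[2,N]}$, $P_{[1,N-1]}$ and $P_{[2,N-1]}$. Let $v$ be real and $z=E+i\eta$ with $0<\eta\le1$. These polynomials have real zeros, and resolvents at $z$ have norm at most $1/\eta$. By Cramer's rule,
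\begin{equation}\label{det}
|P_J(z)|\ge\eta,\qquad \|A_J(E)\|,\ \|A_J(z)\|\le2\eta^{-2}|P_J(z)|.
\end{equation}
Cutting $J$ into two intervals $J_1,J_2$ is a rank two perturbation, which changes the eigenvalue counting function by at most $2$. Therefore
\begin{equation}\label{cut}
\left|\ln\frac{|P_J(z)|}{|P_{J_1}(z)P_{J_2}(z)|}\right|\le4\ln\frac{|z|+2+\max_J|v_k|}{\eta}.
\end{equation}

\subsection{Transport exponents}
Put $A_{-N}(p,z)=A_N(T^{-N}p,z)^{-1}$. The following criterion rests on \cite{DT07}.

\begin{mythm}[{\cite[Theorem 1.5(a)]{JP21}}]\label{JP}
Let $K\ge4$ and $\spec H_p\subset[-K+1,K-1]$, and let $\tau>1$. Suppose that for every $\delta>0$
\[
\int_{-K}^K\Big(\min_{\pm}\max_{1\le\pm j\le(\ln t)^\tau}\|A_j(p,E+i/t)\|^2\Big)^{-1}dE=O(t^{-\delta}).
\]
Then $\beta^+_{\ln}(m)\le\tau$ for every $m>0$.
\end{mythm}

\subsection{Semialgebraic sets}
We identify $\T$ with the unit circle in $\R^2$, so that addition is a polynomial map. A set is semialgebraic of degree at most $B\ge2$ if it is a Boolean combination of sign conditions on $s$ polynomials of degree at most $d$, with $sd\le B$. The number of variables will always be bounded. Such a set has at most $B^C$ connected components, and eliminating quantifiers raises the degree to at most $B^C$. See \cite{BPR96} and \cite[Chapter 9]{Bou05}.

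The discrepancy of a finite sequence in a rectangle $\mathcal R\subset\T^2$ is the largest difference between the proportion of its terms in a subrectangle and the relative area of that subrectangle.

\begin{mylemma}\label{disc}
If a sequence in $\mathcal R$ has discrepancy $\Delta$ and $S\subset\mathcal R$ is semialgebraic of degree at most $B$, then the proportion of terms in $S$ differs from $|S|/|\mathcal R|$ by at most $B^C\Delta^{1/3}$.
\end{mylemma}

\begin{proof}
Divide $\mathcal R$ by a $Q\times Q$ grid, with $Q=\lceil\Delta^{-1/3}\rceil$. Suppose a cell meets both $S$ and its complement. Then either its boundary meets both, or it contains a component of one of them. Each grid line meets $S$ in at most $B^C$ intervals, so there are at most $B^CQ$ such cells. The error is therefore at most $B^C/Q+CQ^2\Delta$.
\end{proof}

By \eqref{SDC} and the inequalities of Weyl and Erd\H os--Tur\'an--Koksma, every orbit segment of $T$ of length $N$ has discrepancy at most $C(c_0)N^{-c}$ in $\T^2$. Likewise, for $0<h<1/(4K)$ the points $(k\omega,kh)$ with $K\le k\le4K$ have discrepancy at most $C(c_0)K^{-c}$ in $\T\times[Kh,4Kh]$.

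\subsection{Tools for large deviations}

\begin{mythm}[Avalanche principle, {\cite[Proposition 2.2]{GS01}}]\label{AP}
Let $g_1,\dots,g_m\in SL_2(\R)$. Suppose that $\|g_j\|\ge\mu>m$ and $\ln\|g_{j+1}\|+\ln\|g_j\|-\ln\|g_{j+1}g_j\|<\frac12\ln\mu$ for all $j$. Then
\[
\Big|\ln\|g_m\cdots g_1\|+\sum_{j=2}^{m-1}\ln\|g_j\|-\sum_{j=1}^{m-1}\ln\|g_{j+1}g_j\|\Big|\le Cm/\mu.
\]
\end{mythm}

\begin{mylemma}\label{cartan}
Let $u$ be a positive multiple of $\ln\|A(x)\|$, where $A$ is $1$-periodic and holomorphic on $|\im x|\le h\le1$. Let $m\ge0$, $d>0$ and $0<s<1/10$. Suppose that $u\le S$ on the strip, where $S\ge0$, that $u\le m+d$ on $\R$, and that every closed real interval of length $sh$ contains a point where $u\ge m-d$. Then
\[
|\{x\in\T:u(x)<m-t\}|\le C\exp\Big(-\frac{ct}{d+Ss}\Big)\qquad(t>0).
\]
\end{mylemma}

\begin{proof}
The three lines theorem gives $u\le m+d+S|\im x|/h$. If $x_0\in\R$ and $u(x_0)\ge m-d$, it follows that $u\le u(x_0)+2d+10Ss$ on $|x-x_0|\le10sh$. Apply Cartan's estimate \cite[Lecture 11]{Lev96} to a matrix element of $A$ that attains the norm at $x_0$. This gives the stated bound for the relative measure in $[x_0-sh,x_0+sh]$. Finally, $O(1/(sh))$ such intervals cover $\T$.
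\end{proof}

\subsection{Parameters}
Write $e(t)=e^{2\pi it}$. We use three powers of $\Lambda$,
\[
Z=\Lambda^{b_1},\qquad Y=\Lambda^{b_2},\qquad M=\Lambda^b.
\]
The letters $C,c$ denote absolute constants that do not depend on the integers $b_1,b_2,b$. We choose $b_1$ large, then $b_2$ large in terms of $b_1$, then $b$ large in terms of $b_2$, and finally $\Lambda\ge\Lambda_0(c_0)$.

An event is \emph{negligible} if its probability is at most $C\exp(-c\Lambda^{3/2})$. A union of $e^{C\Lambda}$ such events is negligible.

We write \eqref{V} as $V(p)=\langle a,\Phi(p)\rangle$, where $a$ is a standard Gaussian vector and $|\Phi(p)|=1$. The event $|a|>M^6$ is negligible, and we discard it. Then $V(T^kp)$ is $e^{C\Lambda}$-Lipschitz in $p$ for $|k|\le e^{3\Lambda}$.

\section{Covariance estimates}\label{seccov}

Let $\Gamma(s)=|\mathcal P|^{-1}\sum_{q\in\mathcal P}\cos(2\pi M^3qs)$, so that $\Gamma(0)=1$.

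\begin{mylemma}\label{cov}
Let $J,J'$ be subintervals of an interval of length $N\le e^{3\Lambda}$. Let $p=(x,y)$, $p'=(x+s,y)$ and $\alpha,\alpha'\in\R$. Then
\[
\Big|\sum_{k\in J}\sum_{k'\in J'}e(\alpha k+\alpha'k')\Big(\E\,V(T^kp)V(T^{k'}p')-\Gamma(s)\delta_{kk'}\Big)\Big|\le NM^{-1/2}.
\]
\end{mylemma}

\begin{proof}
We have $T^k(x,y)=(x+ky+\binom k2\omega,\,y+k\omega)$. Put $F(t)=M^{-9}\sum_{0\le l<M^9}e(lt)$. For $k'=k+d$ the covariance is
\[
\operatorname{Re}\ \frac{F(d\omega)}{|\mathcal P|}\sum_{q\in\mathcal P}e\Big(M^3q\big(s+dy+\tbinom d2\omega\big)\Big)\,e(M^3qd\omega k).
\]
For $d=0$ this equals $\Gamma(s)$. For fixed $d\ne0$ and $q$, the sums over $k$ are geometric. It therefore suffices to show that, for every $\beta\in\R$,
\begin{equation}\label{offdiag}
\frac1{|\mathcal P|}\sum_{q\in\mathcal P}\ \sum_{0<|d|<N}|F(d\omega)|\min\Big(1,\frac1{N\|M^3qd\omega+\beta\|}\Big)\le M^{-1/2}.
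\end{equation}

We use two facts. First, \eqref{SDC} gives
\begin{equation}\label{dio}
\|k\omega\|\ge\frac1{\Lambda^3|k|}\qquad(0<|k|\le e^{4\Lambda}).
\end{equation}
Second, if at most $2N$ points $t_d\in\T$ are $\delta$-separated and we omit one nearest to $-\beta$, then the sum of $1/(N\|t_d+\beta\|)$ over the others is at most $C\Lambda/(N\delta)$.

Consider the $d$ with $\|d\omega\|\ge M^{-4}/10$. For these $|F(d\omega)|\le5M^{-5}$. For fixed $q$, the points $M^3qd\omega$ are $(2\Lambda^3M^4N)^{-1}$-separated. So these $d$ contribute at most $C\Lambda^4/M$ to \eqref{offdiag}.

Now consider the $d$ with $\|d\omega\|<M^{-4}/10$. For two different such values,
\[
\|M^3q(d-d')\omega\|=M^3q\,\|(d-d')\omega\|\ge\frac{M^3}{2\Lambda^3N}.
\]
For each $q$, all of them but one therefore contribute at most $C\Lambda^4M^{-3}$ in total. The remaining one, $d_q$, contributes at most $1/M$ unless
\[
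\|M^3qd_q\omega+\beta\|\le M/N.
\]
In that case call $q$ resonant.

Let $q,q'$ be resonant and put $k=qd_q-q'd_{q'}$. Then $\|k\omega\|\le M^{-3}/5$, and hence
\[
M^3\|k\omega\|=\|M^3k\omega\|\le2M/N.
\]
Since $|k|\le2MN$ and $M>4\Lambda^3$, this contradicts \eqref{dio} unless $k=0$. Thus all resonant primes divide the same nonzero integer $qd_q$, of modulus at most $MN$. There are at most $C\Lambda$ of them. As $|\mathcal P|\ge cM/\ln M$, the left side of \eqref{offdiag} is at most $C(\Lambda^4+\Lambda\ln M)/M\le M^{-1/2}$.
\end{proof}

For a real or complex sequence $v$ on an interval, let
\[
\|v\|_*=\sup_{J,\alpha}|J|^{-1/2}\Big|\sum_{k\in J}e(\alpha k)v_k\Big|,
\]
where $J$ runs over subintervals. We call $v$ \emph{tame} if $\|v\|_*\le\Lambda$. This is a convex condition.

\begin{mylemma}\label{tame}
Outside a negligible event, $\|\xi\|_*\le\Lambda^{4/5}$ on $[1,e^{3\Lambda}]$, and the following hold.
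\begin{enumerate}
\item For all $p\in\T^2$, the sequence $v_k=V(T^kp)$ has $\|v\|_*\le\Lambda^{4/5}$ on $[1,e^{3\Lambda}]$.
\item This sequence is tame there for all real $y$ and all complex $x$ with $|\im x|\le M^{-4}$.
\item For $\lambda\in[e^{-\Lambda},1]$, the spectra of $H_p$ and of its Dirichlet restrictions lie in $I_\lambda$.
\end{enumerate}
\end{mylemma}

\begin{proof}
For fixed $p,\alpha,J$ the sum is Gaussian, with second moment at most $2|J|$ by Lemma \ref{cov}. So it exceeds $\Lambda^{3/4}|J|^{1/2}$ with negligible probability. A net of $e^{C\Lambda}$ points gives (1), and the same argument applies to $\xi$.

Each sum is a trigonometric polynomial in $x$ of degree at most $M^4$. Its supremum on the strip is thus at most $e^{2\pi}$ times its supremum on $\R$. This gives (2).

For (3), let $\psi$ be a unit vector and $D^2=\sum(|\psi_{k+1}|-|\psi_k|)^2$. Summation by parts on consecutive intervals of length $l=\lceil\lambda^{-2/3}\rceil$ gives
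\[
\Big|\sum v_k|\psi_k|^2\Big|\le\Lambda l^{-1/2}+2\Lambda l^{1/2}\sum\big||\psi_{k+1}|^2-|\psi_k|^2\big|\le\Lambda l^{-1/2}+4\Lambda l^{1/2}D.
\]
Hence $|\langle\psi,H_p\psi\rangle|\le2-D^2+\lambda\Lambda l^{-1/2}+4\lambda\Lambda l^{1/2}D\le2+9\Lambda^2\lambda^{4/3}$.
\end{proof}

\section{Technical lemmas}\label{tech}

Replacing $(V,E)$ by $(-V,-E)$ preserves the law of $V$ and the norms of transfer matrices, and $\LA$ is even. In Sections \ref{tech}--\ref{initial} we may therefore assume $E\ge0$.

For $\lambda\in[e^{-\Lambda},1]$ and $0\le E\in I_\lambda$, define $\rho$ and $\theta\in(0,\pi/2]$ by
\[
\rho=\sin\theta=\max\big((1-E^2/4)_+^{1/2},\ \lambda^{2/3}\big).
\]
Let $n$ be the power of $2$ with $n\le\rho^2/\lambda^2<2n$, and let $\mathcal A_n$ be the set of pairs $(\lambda,E)$ giving this $n$. Up to a power of $\Lambda$, $n$ is the localization length. Put
\[
\kappa=\lambda n^{-1/2},\qquad\eta=\kappa/Z,\qquad N_0=Z^2n,\qquad\ell=\max(2,n\Lambda^{-12}).
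\]
Then $1\le n\le e^{2\Lambda}$, $n\rho\ge1/2$ and $1/(2n)\le\kappa/\rho\le1/n$. Either $E=2\cos\theta$, or $\rho=\lambda^{2/3}\le1/n$ and $|E-2\cos\theta|\le(\Lambda^3+2)\rho^2$. In this section $|z-E|\le\kappa$, so in both cases
\begin{equation}\label{drift}
|z-2\cos\theta|/\rho\le3\Lambda^3/n.
\end{equation}

We use variation of constants, the linear form of the modified Pr\"ufer variables of \cite{PF92}. Let $f_k=(\cos k\theta,\sin k\theta)$ and $f_k^\perp=(-\sin k\theta,\cos k\theta)$. For a solution of $\psi_{k+1}+\psi_{k-1}=(z-\lambda v_k)\psi_k$, define $\Psi_k\in\C^2$ by $\psi_k=f_k\cdot\Psi_k$ and $\psi_{k+1}=f_{k+1}\cdot\Psi_k$. Then
\[
\Psi_k=(I+w_k\Pi_k)\Psi_{k-1},\qquad w_k=\frac{z-2\cos\theta-\lambda v_k}\rho,\qquad\Pi_k=f_k^\perp f_k^{\,T}.
\]
These matrices have determinant one. Also $\Pi_k=\sum_{|j|\le1}e^{2ijk\theta}\Pi^{(j)}$ with $\|\Pi^{(j)}\|\le1$. Let $B_J$ be the ordered product of the $I+w_k\Pi_k$ over $J$, and let
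\[
S_J=\sum_{k\in J}w_k\Pi_k,\qquad Q_J=\sum_{\substack{j,k\in J\\ j<k}}w_kw_j\Pi_k\Pi_j,\qquad\delta_J=\Lambda^4(|J|/n)^{1/2}.
\]
The first lemma is a discrete version of the basic estimate of rough path theory \cite{Lyo98}.

\begin{mylemma}\label{prod}
Let $v$ be tame, possibly complex.
\begin{enumerate}
\item If $|J|\le n\Lambda^{-12}$, then $\|S_J\|\le\delta_J$, $\|B_J-I\|\le2\delta_J$ and
\[
\|B_J-I-S_J-Q_J\|\le C\Lambda\delta_J^3.
\]
\item If $|J|\le\ell$, then $\|B_J-I\|\le\Lambda^C(|J|/n)^{1/2}$ and $\|B_J^{\pm1}\|\le\Lambda^C$.
\item For every $J$, $\ln\|A_J(z)\|\le\Lambda^C(1+|J|/n)$.
\end{enumerate}
\end{mylemma}

\begin{proof}
(1) The bound on $S_J$ follows from tameness, \eqref{drift} and $\lambda/\rho\le n^{-1/2}$. Let $R_J=B_J-I-S_J$. We claim that $\|R_J\|\le2\delta_J^2\log_{3/2}|J|$. Since $\delta_J\le\Lambda^{-2}$, this implies $\|B_J-I\|\le2\delta_J$.

The claim is trivial for $|J|=1$. Otherwise split $J$ into consecutive intervals $J_1,J_2$ of length at most $2|J|/3$. Then
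\[
R_J=R_{J_1}+R_{J_2}+(B_{J_2}-I)(B_{J_1}-I).
\]
By induction the last term has norm at most $4\delta_{J_1}\delta_{J_2}\le2\delta_J^2$. As $\delta_{J_1}^2+\delta_{J_2}^2=\delta_J^2$, the claim follows.

Next, $Q_J=Q_{J_1}+Q_{J_2}+S_{J_2}S_{J_1}$. Hence $R'_J=R_J-Q_J$ satisfies $\|R'_J\|\le\|R'_{J_1}\|+\|R'_{J_2}\|+C\Lambda\delta_J^3$. Since $\delta_{J_1}^3+\delta_{J_2}^3\le(2/3)^{1/2}\delta_J^3$, a second induction finishes (1).

(2) This follows from (1) unless $\ell=2>n\Lambda^{-12}$. In that case it follows from $|w_k|\le\Lambda^4$.

(3) Cut $J$ into intervals of length at most $\ell$ and use (2). The change of coordinates costs a factor $C/\rho\le Ce^\Lambda$.
\end{proof}

\begin{mylemma}\label{obs}
Let $v$ be tame on $J=(j,j+\ell]$. For every solution and every $k\in[j,j+\ell]$,
\[
n\|\Psi_k\|^2\le\Lambda^C\sum_{i\in J}|\psi_i|^2.
\]
\end{mylemma}

\begin{proof}
By Lemma \ref{prod}(2), the norms $\|\Psi_k\|$ agree up to a factor $\Lambda^C$. If $n\le\Lambda^{20}$, it suffices to note that $\|\Psi_i\|\le\rho^{-1}(|\psi_i|+|\psi_{i+1}|)$ and $\rho^{-1}\le2n$.

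Let $n>\Lambda^{20}$ and $h=\min(\ell/2,\lfloor\pi/(2\theta)\rfloor)$. Then $\Lambda^{-12}/4\le h\theta\le\pi/2$. Let $i$ lie in the first half of $J$. Sum the identities $\psi_{k+1}-\psi_k=(f_{k+1}-f_k)\cdot\Psi_k$ over $i\le k<i+h$, and use $\|\Psi_k-\Psi_i\|\le2\Lambda^{-2}\|\Psi_i\|$. This gives
\[
\psi_{i+h}=f_{i+h}\cdot\Psi_i+O(h\theta\Lambda^{-2}\|\Psi_i\|).
\]
Since $|f_i\cdot\Psi_i|+|f_{i+h}\cdot\Psi_i|\ge\sin(h\theta)\|\Psi_i\|$, we get $|\psi_i|+|\psi_{i+h}|\ge c\Lambda^{-12}\|\Psi_i\|$. Now square and sum over $i$.
\end{proof}

\begin{mylemma}\label{stab}
Let $N\in\{N_0,2N_0\}$ and $z\in\{E+i\eta,E+2i\eta\}$. Let $v,v'$ be real sequences on $[1,N]$ with $\|v\|_*,\|v'\|_*\le\Lambda/2$. Suppose that $[1,N]$ is divided into intervals $J$ of length $D\le\ell$ with $\|B_J(v)-B_J(v')\|\le\epsilon$. Then
\[
\big|\ln|P_N(v,z)|-\ln|P_N(v',z)|\big|\le\Lambda^CZ\epsilon N/D.
\]
\end{mylemma}

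\begin{proof}
Replace $v$ by $v'$ one interval at a time, from left to right. All intermediate sequences are tame. For any one of them, let $\psi,\tilde\psi$ be the solutions with $\psi_0=\tilde\psi_{N+1}=0$ and $\psi_1=\tilde\psi_N=1$. Their Wronskian gives $|P_N|=\rho|\det(\Psi_k,\tilde\Psi_k)|$ for $0\le k\le N$.

For $\Psi=(\Psi^1,\Psi^2)$ let $\mathcal F(\Psi)=\im(\Psi^2\overline{\Psi^1})$. Then $\rho\mathcal F(\Psi_k)=\im(\psi_{k+1}\overline{\psi_k})$, so
\[
\mathcal F(\Psi_k)=\frac{\im z}\rho\sum_{i=1}^k|\psi_i|^2,\qquad\mathcal F(\tilde\Psi_k)=-\frac{\im z}\rho\sum_{i=k+1}^N|\tilde\psi_i|^2.
\]
One of the two sums has at least $\ell$ terms, and $\im z/\rho\ge1/(2Zn)$. By Lemma \ref{obs}, the values of $\mathcal F$ at $\Psi_k/\|\Psi_k\|$ and $\tilde\Psi_k/\|\tilde\Psi_k\|$ differ by at least $\Lambda^{-C}Z^{-1}$. On the unit sphere, $\mathcal F$ is Lipschitz and invariant under multiplication by a phase. Therefore
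\[
|\det(\Psi_k,\tilde\Psi_k)|\ge\Lambda^{-C}Z^{-1}\|\Psi_k\|\|\tilde\Psi_k\|.
\]
For $J=(j,k]$ we have $\Psi_k=B_J\Psi_j$, and neither $\Psi_j$ nor $\tilde\Psi_k$ depends on the potential in $J$. Also $\|\Psi_j\|\le\Lambda^C\|\Psi_k\|$. So one replacement, or its reverse, multiplies $|P_N|$ by at most $1+\Lambda^CZ\epsilon$.
\end{proof}

\section{The Anderson model}\label{anderson}

We need three facts about the Gaussian Anderson model, uniformly up to the band edges. The first uses the relation between exponents and entropy that goes back to Furstenberg and Ledrappier; see \cite{Led84}.

\begin{mylemma}\label{Alow}
For $0<\lambda\le1$ and $E\ge0$, put $\tau=|E-2|^{1/2}+\lambda^{2/3}$. Then $\LA(E)\ge c\lambda^2/\min(1,\tau)^2$. In particular, $\LA(E)\ge\Lambda^{-4}/n$ on $\mathcal A_n$.
\end{mylemma}

\begin{proof}
Take a stationary version of the chain $r'=W-\lambda\xi$, $W=E-1/r$, on the projective line. The law of $r$ has a bounded density. It follows that $\ln|r|$ is integrable and that the differential entropy $h(r)$ is finite. The $r$'s are ratios of consecutive values of a solution, so $\E\ln|r|\le\LA(E)$. By a change of variables, the mutual information of $\xi$ and $r'$ is
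\begin{equation}\label{info}
h(r')-h(W)=2\E\ln|r|\le2\LA(E).
\end{equation}

Suppose that $\Prob(|r-r_0|\le t)\ge1/3$ for some $r_0$ and some $t\ge\lambda$. Let $g(r)=\arctan((r-r_0)/t)$. Then
\[
\E[\operatorname{sgn}(\xi)g(r')]=-\tfrac12\E\big[g(W+\lambda|\xi|)-g(W-\lambda|\xi|)\big]\le-c\lambda/t,
\]
as one sees by restricting to the event $|r'-r_0|\le t$, $1/10\le|\xi|\le10$. For independent $\xi$ and $r'$ this expectation would vanish. Pinsker's inequality and \eqref{info} now give $\LA(E)\ge c\lambda^2/t^2$.

We can always take $t=2$. Indeed, either $\Prob(|r|\le1)\ge1/2$, or $\Prob(|r'-E|\le2)\ge\frac12\Prob(|\xi|\le1)\ge1/3$. It remains to show that $t=C\tau$ works when $\tau$ is small.

Put $s=r-1$, so that $s'=s/(1+s)+E-2-\lambda\xi$. Let $g_t(s)=\operatorname{arccot}(s/t)\in(0,\pi)$ and
\[
\Delta_t(s)=g_t\Big(\frac s{1+s}\Big)-g_t(s)+\pi\mathbf 1_{s<-1}=\int_{1/s}^{1+1/s}\frac{t\,dw}{1+t^2w^2}.
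\]
By stationarity and Taylor's formula,
\[
\E\Delta_t=\pi\Prob(s<-1)+O\big(|E-2|/t+\lambda^2/t^2\big),
\]
and the error is $O(\tau)$ for $t\ge\tau$. Since $\Delta_\tau\le\tau$, we get $\Prob(s<-1)\le C\tau$. Hence $\E\Delta_t\le C\tau$ for all $t\ge\tau$. If $t\le1$ and $|s|>t$, then $\Delta_t\ge t/5$. So $\Prob(|s|>t)\le C\tau/t$ for $\tau\le t\le1$, as required.

Finally, $\tau\le C\Lambda^{3/2}\rho$ on $\mathcal A_n$.
\end{proof}

\begin{mylemma}\label{Amod}
On $\mathcal A_n$, $0\le\LA(E+it)-\LA(E)\le\Lambda^CZ^{-1/2}/n$ for $0\le t\le2\eta$.
\end{mylemma}

\begin{proof}
Let $\nu$ be the density of states measure. Then
\begin{equation}\label{thou}
\LA(E+it)-\LA(E)=\frac12\int\ln\Big(1+\frac{t^2}{(E'-E)^2}\Big)d\nu(E').
\end{equation}
By Lemmas \ref{tame} and \ref{prod}(3), $n\LA(E+i\kappa)\le\E\ln\|A_n(E+i\kappa)\|\le\Lambda^C$. Here the negligible event is handled by the Cauchy--Schwarz inequality. So \eqref{thou} is at most $\Lambda^C/n$ for $t=\kappa$. Consequently $\nu([E-\kappa,E+\kappa])\le\Lambda^C/n$, and for $t\le2\eta$ the region $|E'-E|>\kappa$ contributes at most $\Lambda^CZ^{-2}/n$. By integration by parts, it now suffices to prove
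\begin{equation}\label{weg}
\nu([E-s\kappa,E+s\kappa])\le\Lambda^Cs^{1/2}/n\qquad(0<s\le1/5).
\end{equation}

Let $N=\lceil4n/s\rceil$ and let $\nu_N$ be the expected normalized eigenvalue counting measure of $H_N$. On intervals, $\nu$ and $\nu_N$ differ by at most $4/N$. The mean of $\xi_1,\dots,\xi_N$ is independent of the deviations from it. So $\nu_N$ is the convolution of a positive measure with a Gaussian of standard deviation $w=\lambda N^{-1/2}$, and $s\kappa\le\kappa(s/5)^{1/2}\le w\le\kappa/2$. The density of such a measure at a point is at most $C/w$ times the mass within distance $w$ of that point. Hence
\[
\nu_N([E-s\kappa,E+s\kappa])\le Cs^{1/2}\nu_N([E-\kappa,E+\kappa]),
\]
and \eqref{weg} follows.
\end{proof}

\begin{mylemma}\label{Aconc}
Fix $(\lambda,E)\in\mathcal A_n$, $N\in\{N_0,2N_0\}$ and $z\in\{E+i\eta,E+2i\eta\}$. Outside a negligible event,
\[
\big|\ln|P_N(\xi,z)|-N\LA(z)\big|\le\Lambda^CZ^{3/2}.
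\]
\end{mylemma}

\begin{proof}
Cut $[1,N]$ into at most $2Z$ intervals $J$ of length $Zn$. When $\xi$ is tame, this costs $C\Lambda Z$ by \eqref{cut}. The variables $\ln|P_J(z)|$ are independent and identically distributed. Apply \eqref{cut} in expectation at the lengths $2^jZn$, and use \eqref{det} to identify the limit. This shows that their mean is $Zn\LA(z)+O(\Lambda)$.

These variables are at least $\ln\eta\ge-3\Lambda$. By Lemma \ref{prod}(3), they are at most $\Lambda^CZ$ outside a negligible event, and truncation at this level changes the mean by at most $1$. Hoeffding's inequality for the truncated variables completes the proof.
\end{proof}

\section{The initial scale}\label{initial}

The goal of this section is the following estimate.

\begin{mythm}\label{start}
Outside a negligible event, the following holds for all $n$ and all $(\lambda,E)\in\mathcal A_n$, with $\gamma=\LA(\lambda,E)$:
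\begin{gather*}
\sup_{\T^2}u_{N_0}\le(1+\Lambda^{-2})\gamma,\\
\sup_y|\{x:u_{2N_0}(x,y)<(1-\Lambda^{-2})\gamma\}|\le e^{-\Lambda^2}.
\end{gather*}
\end{mythm}

We begin at complex energies, where the comparison holds for every phase.

\begin{mylemma}\label{compare}
Outside a negligible event,
\[
\big|\ln|P_N(p,z)|-N\LA(E)\big|\le\Lambda^CZ^{3/2}
\]
for all $n$, $(\lambda,E)\in\mathcal A_n$, $p\in\T^2$, $N\in\{N_0,2N_0\}$ and $z\in\{E+i\eta,E+2i\eta\}$.
\end{mylemma}

\begin{proof}
By Lemma \ref{Amod} we may replace $\LA(E)$ by $\LA(z)$. For fixed $n$, both terms are then $e^{C\Lambda}$-Lipschitz in $(\lambda,E,p)$. Using a net, we may fix these parameters.

Let $v_k=V(T^kp)$. If $n\ge Y^2$, put $D=n/Y$ and $D_0=n/Y^2$. Otherwise put $D=D_0=1$. All intervals below are dyadic subintervals of $[1,N]$. We will couple $v$ and $\xi$ so that, outside a negligible event,
\begin{equation}\label{blocks}
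\|B_J(v)-B_J(\xi)\|\le\Lambda^CY^{-1/2}D/n\qquad\text{whenever }|J|=D.
\end{equation}
By Lemma \ref{stab}, the two values of $\ln|P_N|$ then differ by at most $\Lambda^CZ^3Y^{-1/2}\le1$, and Lemma \ref{Aconc} finishes the proof.

\emph{Coarse scales.} Put $\zeta_I^j(v)=\sum_{k\in I}e^{2ijk\theta}v_k$. Consider the vector of real and imaginary parts of $D_0^{-1/2}\zeta^j_I$, for $|j|\le1$ and $|I|=D_0$. Its dimension is at most $CZ^2Y^2$. Let $\Sigma$ and $\Sigma_0$ be its covariance matrices for $v$ and for $\xi$. By Lemma \ref{cov}, their entries differ by at most $CZ^2Y^2M^{-1/2}$. Hence
\[
\|\Sigma^{1/2}-\Sigma_0^{1/2}\|\le\|\Sigma-\Sigma_0\|^{1/2}\le M^{-1/5}.
\]
Realize the two vectors as $\Sigma^{1/2}g$ and $\Sigma_0^{1/2}g$ with the same standard Gaussian vector $g$, and sample $v$ and $\xi$ from their conditional laws. Outside a negligible event,
\begin{equation}\label{coarse}
\|S_I(v)-S_I(\xi)\|\le M^{-1/6}\qquad\text{whenever }|I|=D_0.
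\end{equation}
If $n<Y^2$, this is already \eqref{blocks}. Assume now that $n\ge Y^2$.

\emph{Fine scales.} Let $|J|=D$. We claim that for both $v$ and $\xi$, outside a negligible event,
\begin{equation}\label{fine}
\Big\|\sum_{I\subset J,\ |I|=D_0}Q_I\Big\|\le\Lambda^CY^{-1/2}D/n.
\end{equation}
Write $I^-,I^+$ for the left and right halves of $I$. The sum in \eqref{fine} equals
\[
\sum_{d=1,2,4,\dots,D_0/2}\ \ \sum_{I\subset J,\ |I|=2d}S_{I^+}S_{I^-}.
\]
There are at most $C\Lambda$ values of $d$, so fix one. By \eqref{drift},
\[
S_{I^\pm}=-\frac\lambda\rho\sum_{|j|\le1}\zeta^j_{I^\pm}\Pi^{(j)}+O(\Lambda^3d/n).
\]
For tame sequences the error terms contribute at most $\Lambda^C(D/d)(d/n)^{3/2}\le\Lambda^CY^{-1}D/n$.

For the main terms, group the intervals $I$ into $D/(2dY)$ runs of $Y$ consecutive ones, and apply Lemma \ref{cov} to a single run, of length $2dY$. The covariances of the $\zeta^j_{I^\pm}$ in the run differ from their values for $\xi$ by $O(dYM^{-1/2})$. For $\xi$, sums over disjoint intervals are independent. So in both models the covariance matrix has norm at most $Cd$, and the sum of $\zeta^j_{I^+}\zeta^{j'}_{I^-}$ over the run has mean $O(d)$. By the Hanson--Wright inequality \cite{RV13}, this sum has modulus at most $C\Lambda^2dY^{1/2}$ outside a negligible event. Multiplying by the number of runs and by $\lambda^2/\rho^2\le1/n$ gives \eqref{fine}.

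\emph{Conclusion.} By Lemma \ref{prod}(1) and \eqref{fine}, in both models
\[
B_J=\mathrm{Id}+\sum_IS_I+\sum_{I<I'}S_{I'}S_I+O(\Lambda^CY^{-1/2}D/n),
\]
where $I,I'\subset J$ have length $D_0$. Now \eqref{coarse} gives \eqref{blocks}.
\end{proof}

The next lemma allows us to return to real energies. It is a form of Wegner's argument \cite{Weg81} for five operators at once.

\begin{mylemma}\label{five}
Outside a negligible event, the following holds for all $n$, $(\lambda,E)\in\mathcal A_n$ and $(x,y)\in\T^2$. At least one of the points $p_i=(x+iZ^{-1}M^{-4},y)$, $i=0,1,\dots,4$, satisfies
\[
\dist\big(E,\spec H_{2N_0}(p_i)\big)\ge e^{-\Lambda^2}.
\]
\end{mylemma}

\begin{proof}
Let $N=2N_0$. Eigenvalues are $e^{C\Lambda}$-Lipschitz in the parameters, so we may pass to a net of $e^{4\Lambda^2+C\Lambda}$ values of $(\lambda,E,x,y)$. Fix one of them. By Lemma \ref{tame}, it suffices to bound by $e^{-5\Lambda^2+C\Lambda}$ the probability that all five potentials are tame and all five distances are at most $2e^{-\Lambda^2}$.

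\emph{Five directions in coefficient space.} Let $G_{ij}=\Gamma((i-j)Z^{-1}M^{-4})$. For a real unit vector $(t_0,\dots,t_4)$ and $g(w)=\sum t_jw^j$,
\[
\sum_{i,j}G_{ij}t_it_j=\frac1{|\mathcal P|}\sum_{q\in\mathcal P}\Big|g\Big(e\Big(\frac q{ZM}\Big)\Big)\Big|^2.
\]
On the unit circle, $|g(w)|\ge c\prod\min(1,|w-w_j|)$, where the $w_j$ are the roots of $g$. At most $CM/\Lambda<|\mathcal P|/2$ values of $q$ put $e(q/(ZM))$ within $1/(\Lambda Z)$ of a root. Hence $G\ge c(\Lambda Z)^{-8}$. Define
\[
\Phi_i=N^{-1/2}\sum_{k=1}^N\Phi(T^kp_i),\qquad h_j=\sum_i(G^{-1})_{ji}\Phi_i,\qquad U=(\Lambda Z)^9.
\]
By Lemma \ref{cov}, the Gram matrix of the $\Phi_i$ is $G+O(M^{-1/2})$. So the $h_j$ are linearly independent and $|h_j|\le U$.

Fix $i,j$ and write
\[
N^{1/2}\langle h_j,\Phi(T^kp_i)\rangle=\delta_{ij}+\varepsilon_k,\qquad\varepsilon_I(\alpha)=\sum_{k\in I}e(\alpha k)\varepsilon_k.
\]
By Lemma \ref{cov} again,
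\begin{equation}\label{eps}
|\varepsilon_I(\alpha)|\le UNM^{-1/2}\qquad\text{for all intervals }I\subset[1,N].
\end{equation}

\emph{The motion of eigenvalues.} Let $\psi$ be a real unit eigenvector of $H_N$ for a tame real potential, with eigenvalue within $\kappa$ of $E$. We claim that
\begin{equation}\label{resp}
\Big|\sum_k\varepsilon_k\psi_k^2\Big|\le\frac1{10}.
\end{equation}
We have $\psi_k^2=\sum_{|m|\le1}e^{2imk\theta}F_m(\Psi_k)$ with fixed quadratic forms $F_m$. Let $J$ be a dyadic interval of length $\ell$. For $k\in J$, telescope $F_m(\Psi_k)$ along the left endpoints of the dyadic intervals $I$ with $k\in I\subset J$. Lemma \ref{prod}(2) gives
\begin{equation}\label{para}
\Big|\sum_{k\in J}\varepsilon_k\psi_k^2\Big|\le\Lambda^C\max_{k\in J}\|\Psi_k\|^2\ \sup_{\alpha,\,d\le\ell}\ (d/n)^{1/2}\sum_{I\subset J,\ |I|=d}|\varepsilon_I(\alpha)|.
\end{equation}
For $d>n/Y$, the expression under the supremum is at most $CUYZ^2M^{-1/2}n$, by \eqref{eps}.

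For $d\le n/Y$, put $\Phi_I=\sum_{k\in I}e(\alpha k)\Phi(T^kp_i)$, so that $|\varepsilon_I(\alpha)|\le d+N^{1/2}|\langle h_j,\Phi_I\rangle|$. Group the $I$ into at most $2n/(dY)$ runs of at most $Y$ consecutive intervals. Within a run, the Gram matrix of the $\Phi_I$ has norm at most $2d$, by Lemma \ref{cov}. So the sum of $|\langle h_j,\Phi_I\rangle|$ over a run is at most $U(2dY)^{1/2}$. The expression under the supremum is therefore at most $CUZY^{-1/2}n$.

By Lemma \ref{obs}, the left side of \eqref{para} is at most $\Lambda^CUZY^{-1/2}\sum_{k\in J}\psi_k^2$. Summing over $J$ gives \eqref{resp}, since $b_2$ is large in terms of $b_1$.

\emph{The probability bound.} Write $a=a^\perp+\sum t_jh_j$, with $a^\perp$ orthogonal to all $h_j$, and condition on $a^\perp$. The density of $t\in\R^5$ is at most $U^5$. The set $\mathcal K$ of $t$ for which all five potentials are tame is convex.

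For each $i$ choose the index of an eigenvalue of $H_N(p_i)$, and call that eigenvalue $E_i(t)$. There are $N^5$ choices. The eigenvalues are simple. By first order perturbation theory and \eqref{resp},
\[
\big|\lambda^{-1}N^{1/2}\partial_{t_j}E_i-\delta_{ij}\big|\le1/10\qquad\text{if }t\in\mathcal K\text{ and }|E_i(t)-E|\le\kappa.
\]
Suppose that $t,t'\in\mathcal K$ both satisfy $|E_i-E|\le2e^{-\Lambda^2}$ for all $i$. Choose $i$ with $|t'_i-t_i|$ maximal, and assume $t'_i>t_i$. Along the segment from $t$ to $t'$, the derivative of $E_i$ is at least $\frac12\lambda N^{-1/2}|t'-t|_\infty$ whenever $|E_i-E|\le\kappa$. In particular $E_i$ cannot leave this window and return to it. It follows that $|t'-t|_\infty\le8\lambda^{-1}N^{1/2}e^{-\Lambda^2}$.

The probability in question is thus at most $(8NU\lambda^{-1}N^{1/2}e^{-\Lambda^2})^5\le e^{-5\Lambda^2+C\Lambda}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{start}}]
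By Lemma \ref{Alow}, $\gamma N_0\ge\Lambda^{-4}Z^2$. Lemma \ref{compare} and \eqref{det} give
\[
u_{N_0},\ u_{2N_0}\le(1+\Lambda^CZ^{-1/2})\gamma\qquad\text{on }\T^2.
\]
For $b_1$ large this implies the first assertion.

Let $N=2N_0$, and let $p_i$ be a point given by Lemma \ref{five}. For $d\ge e^{-\Lambda^2}$,
\[
\ln\frac{d^2+\eta^2}{d^2}\le C\Lambda^2\ln\frac{d^2+4\eta^2}{d^2+\eta^2}.
\]
Sum this over the distances $d$ from $E$ to the eigenvalues of $H_N(p_i)$. By Lemma \ref{compare},
\[
\ln\frac{|P_N(p_i,E+i\eta)|}{|P_N(p_i,E)|}\le C\Lambda^2\ln\frac{|P_N(p_i,E+2i\eta)|}{|P_N(p_i,E+i\eta)|}\le\Lambda^CZ^{3/2}.
\]
Hence $u_N(p_i)\ge(1-\Lambda^CZ^{-1/2})\gamma$.

By Lemmas \ref{tame}(2) and \ref{prod}(3), $u_N\le\Lambda^C\gamma$ for $|\im x|\le M^{-4}$. Apply Lemma \ref{cartan} to $u_N(\cdot,y)/\gamma$ with
\[
m=1,\quad d=\Lambda^CZ^{-1/2},\quad h=M^{-4},\quad s=4/Z,\quad S=\Lambda^C,\quad t=\Lambda^{-2}.
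\]
The resulting bound is $C\exp(-\Lambda^{-C}Z^{1/2})\le e^{-\Lambda^2}$ for $b_1$ large.
\end{proof}

\section{Large deviations at all scales}\label{secldt}

From now on, $V$ is fixed so that both $V$ and $-V$ avoid the negligible events above. This has probability at least $1-e^{-\Lambda}$, and Theorem \ref{start} is available for energies of either sign. The induction below follows the scheme of \cite{BGS01}. We give the details because $\gamma$ may be exponentially small in $\Lambda$, and because we need estimates for each fixed $y$.

\begin{mythm}\label{LDT}
Let $\lambda\in[e^{-\Lambda},1]$, $E\in I_\lambda$ and $\gamma=\LA(\lambda,E)$. Then $|L-\gamma|\le\gamma/\Lambda$. Moreover, for all $N\ge e^{C\Lambda}$,
\[
\sup_{\T^2}u_N\le L+N^{-c},\qquad\sup_y|\{x:u_N(x,y)<L-N^{-c}\}|\le e^{-N^c}.
\]
\end{mythm}

\begin{proof}
Let $K_0=\lceil e^{3\Lambda}\rceil$. For every $m$ we have $0\le u_m\le\Lambda$ on $|\im x|\le M^{-4}$. Since $\|A\|^2+\|A\|^{-2}=\|A\|_{\rm HS}^2$ on $SL_2(\R)$, the superlevel sets of $u_m$ are semialgebraic of degree at most $(mK_0)^C$. Integrating Lemma \ref{disc} over the level gives
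\begin{equation}\label{birk}
\Big|\frac1{N'}\sum_{0\le k<N'}u_m(T^kp)-L_m\Big|\le(mK_0)^C(N')^{-c}\qquad\text{for all }p.
\end{equation}

Fix a large absolute integer $R$. Call $(N,K,\gamma',d)$ \emph{admissible} if
\begin{gather*}
K\ge\max(K_0,N),\qquad K^{-2}\le d\le\gamma'/100,\qquad\gamma'N\ge10R^2\ln K,\\
\sup u_N\le\gamma'+d,\qquad\sup_y|\{x:u_{2N}<\gamma'-d\}|\le K^{-2R^2}.
\end{gather*}
By Theorem \ref{start} and Lemma \ref{Alow}, $(N_0,K_0,\gamma,\Lambda^{-2}\gamma)$ is admissible.

Given an admissible quadruple, set $\gamma''=2L_{2N}-L_N$. Then $|\gamma''-\gamma'|\le4d$. Let $K^{10}\le N'\le K^{R^2}$. The map $T$ sends horizontal circles isometrically to horizontal circles. So for each $y$, and for $x$ outside a set of measure at most $K^{-9}$, we have $u_{2N}(T^kp)\ge\gamma'-d$ for all $0\le k\le N'$. For these $k$, also $u_N(T^kp)\ge\gamma'-3d$.

For each $0\le i<N$, Theorem \ref{AP} therefore applies to the matrices $A_N(T^{i+jN}p)$, with $\mu=e^{(\gamma'-3d)N}$. Averaging over $i$ gives, for these $x$,
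\begin{equation}\label{aval}
u_{N'}(p)=\frac1{N'}\sum_{0\le k<N'}(2u_{2N}-u_N)(T^kp)+O(\Lambda N/N').
\end{equation}
Integrating at $N'=K^{10}$ gives $|L_{K^{10}}-\gamma''|\le K^{-8}$.

Now let $K^R\le N'\le K^{R^2}$. By subadditivity and \eqref{birk}, for every $p$,
\[
u_{N'}(p)\le\frac1{N'}\sum_{0\le k<N'}u_{K^{10}}(T^kp)+\frac{C\Lambda K^{10}}{N'}\le\gamma''+K^{-7}.
\]
By \eqref{aval} and \eqref{birk}, $u_{N'}\ge\gamma''-K^{-7}$ outside a set of $x$ of measure at most $K^{-9}$. Lemma \ref{cartan}, with $h=M^{-4}$, $sh=2K^{-9}$ and $S=\Lambda$, improves this to
\begin{equation}\label{step}
\sup u_{N'}\le\gamma''+K^{-2},\qquad\sup_y|\{x:u_{N'}<\gamma''-K^{-2}\}|\le e^{-K}.
\end{equation}
Recall that $\gamma\ge ce^{-2\Lambda}$. Hence $(K^R,K^R,\gamma'',K^{-2})$ is admissible provided $\gamma''\ge\gamma/2$.

Iterating, we obtain $K_{j+1}=K_j^R$ and numbers $\gamma_j$ with $\gamma_0=\gamma$ and
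\[
\sum_j|\gamma_{j+1}-\gamma_j|\le4\Lambda^{-2}\gamma+4\sum_jK_j^{-2}\le\gamma/\Lambda.
\]
In particular the proviso holds at every step. Since $|L_{K_j^{10}}-\gamma_{j+1}|\le K_j^{-8}$, the $\gamma_j$ converge to $L$, and $|\gamma_{j+1}-L|\le5K_j^{-2}$. The ranges $[K_j^R,K_j^{R^2}]$ cover all $N\ge K_0^R$, so \eqref{step} completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Part (1) follows from Lemma \ref{tame}(3) and Theorem \ref{LDT}. With Lemma \ref{Alow}, it gives (2) on $I_\lambda$. By the Thouless formula, $L$ increases as $E$ moves away from $I_\lambda$.
\end{proof}

\section{Transport and localization}\label{secloc}

Fix $\lambda\in[e^{-\Lambda},1]$ and put $\gamma_*=\frac12\inf_EL(\lambda,E)>0$. In this section $N$ is large in terms of $V$, $\lambda$ and $\omega$.

\begin{proof}[{\bf Proof of Theorem \ref{loc}: transport}]
We argue as in \cite{JP21}. Let $E\in\R$, and let $E'$ be the nearest point of $I_\lambda$. The zeros of the entries of a transfer matrix lie in $I_\lambda$. So their moduli at $E+i/t$ are at least as large as at $E'$.

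Take $N=\lceil(\ln t)^2\rceil$. By Theorem \ref{LDT}, the set where $u_N\ge\gamma_*$ at energy $E'$ has measure at least $1/2$. It is semialgebraic of degree at most $N^C$. By Lemma \ref{disc}, for every $p$ it contains $T^jp$ for some $j\in[1,N^C]$ and for some $j\in[-N^C,-N-1]$. Since $A_N(T^jp)=A_{j+N}(p)A_j(p)^{-1}$, one of these two factors has norm at least $e^{\gamma_*N/2}$. This exceeds every power of $t$, so Theorem \ref{JP} applies with an absolute $\tau$.
\end{proof}

For localization we eliminate double resonances as in \cite{BG00,BGS01}. Those papers vary the frequency. Ours is fixed, so we use the following variant of their lemma on steep lines.

\begin{mylemma}\label{steep}
Let $K$ be an integer, large in terms of $c_0$. Let $\Omega\subset\T^3$ be semialgebraic of degree at most $B$, and suppose that every fiber $\Omega(y,y')=\{x':(y,y',x')\in\Omega\}$ has measure at most $K^{-6}$. For arbitrary $s_k\in\T$, put $\mathcal Y_k=\{y:(y,\,y+k\omega,\,ky+s_k)\in\Omega\}$. Then
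\[
\sum_{K\le|k|\le4K}|\mathcal Y_k|\le B^CK^{-c}.
\]
\end{mylemma}

\begin{proof}
We treat $k>0$; negative $k$ are handled in the same way. For fixed $k$ and $x'$, the set of $y$ with $(y,y+k\omega,x')\in\Omega$ consists of at most $B^C$ arcs. If their total length is $l(x')$, they contain at most $B^C+kl(x')$ solutions of $ky+s_k=x'$. Integrating in $x'$ gives
\begin{equation}\label{each}
|\mathcal Y_k|\le B^C/K+K^{-6}.
\end{equation}

We show that most $k$ satisfy a much better bound. Let $h=K^{-3}$. The set $\mathcal Y_k$ is defined by at most $B$ trigonometric polynomials of degree at most $CBK$, so it consists of at most $B^CK$ arcs. Thus $|\mathcal Y_k|\le B^CK^{-2}$ unless $\mathcal Y_k$ contains a closed arc of length $2h$.

In the latter case $(k\omega,kh)$ belongs to the set $S$ of pairs $(\alpha,\beta)\in\T^2$ with this property: there is $y_0$ such that for all $y\in[y_0,y_0+h]$,
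\[
\beta\in\Omega(y+h,\,y+h+\alpha)-\Omega(y,\,y+\alpha).
\]
The set $S$ is semialgebraic of degree at most $B^C$. Each difference set above has measure at most $B^CK^{-6}$, and $[y_0,y_0+h]$ contains one of the $K^3$ multiples of $h$. So for each $\alpha$, the fiber of $S$ has measure at most $B^CK^{-3}$. The relative area of $S$ in $\T\times[Kh,4Kh]$ is therefore at most $B^C/K$. By Lemma \ref{disc}, at most $B^CK^{1-c}$ values of $k$ have $(k\omega,kh)\in S$. For these we use \eqref{each}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{loc}: localization}]
Call $p$ \emph{$(N,E)$-regular} if, for one of the four intervals $J=[-N+i,N-j]$ with $i,j\in\{0,1\}$, the matrix $H_J(p)-E$ is invertible and
\[
|(H_J(p)-E)^{-1}(0,k)|\le\tfrac12e^{-\gamma_*N}
\]
at both endpoints $k$ of $J$. Otherwise call $p$ singular. The set of singular pairs $(p,E)$ is semialgebraic of degree at most $N^C$. If $H_p\psi=E\psi$ and $T^kp$ is regular, then
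\begin{equation}\label{poisson}
|\psi_k|\le e^{-\gamma_*N}\max_{|j-k|\le N+1}|\psi_j|.
\end{equation}

Let $E\in I_\lambda$ and fix $y$. By Theorem \ref{LDT}, for $x$ outside a set of measure $e^{-N^c}$, one of the four determinants $P_J(E)$ has modulus at least $e^{2NL-o(N)}$. The numerators in Cramer's rule are at most $e^{NL+o(N)}$. So such $p$ are regular. The determinants are Lipschitz in $E$ with constant $e^{O(N)}$, so these $p$ remain regular at all energies within $e^{-\gamma_*N^2/2}$ of $E$.

Let $H_p\psi=E\psi$ with $E\in I_\lambda$, $|\psi_k|=O(1+|k|)$ and $|\psi_0|^2+|\psi_1|^2=1$. By Shnol's theorem \cite{CL90}, it suffices to prove that all such $\psi$ decay exponentially. By Lemma \ref{disc}, for a suitable constant $C_1$ there are $k_\pm$ with $2\le\pm k_\pm\le N^{C_1}$ such that $T^{k_\pm}p$ are $(N^2,E)$-regular. Restrict $\psi$ to $W=(k_-,k_+)$. By \eqref{poisson}, for large $N$,
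\begin{equation}\label{near}
\dist(E,\spec H_W(p))\le e^{-\gamma_*N^2/2}.
\end{equation}

Now fix $x$. Let $\Omega_N$ be the set of $(y,y',x')$ for which there are an energy $E$ and an interval $W\subset[-N^{C_1},N^{C_1}]$ such that \eqref{near} holds at $p=(x,y)$ and $(x',y')$ is $(N,E)$-singular. This set is semialgebraic of degree at most $N^C$. For each $y$, at most $N^C$ eigenvalues occur in \eqref{near}, and they all lie in $I_\lambda$. So the fibers $\Omega_N(y,y')$ have measure at most $N^Ce^{-N^c}$.

Apply Lemma \ref{steep} with $s_k=x+\binom k2\omega$ and $K=N^{C_2}$, where the integer $C_2$ is so large that the bound is at most $N^{-2}$. By the Borel--Cantelli lemma, for almost every $y$ and all large $N$, no $k$ with $K\le|k|\le4K$ has $y\in\mathcal Y_k$.

For such $y$ and any $\psi$ as above, \eqref{near} shows that $T^kp$ is $(N,E)$-regular for all $K\le|k|\le4K$, once $N$ is large. Iterating \eqref{poisson} $\lfloor K/(N+1)\rfloor$ times gives $|\psi_k|\le e^{-\gamma_*|k|/4}$ for $2K\le|k|\le3K$. As $N$ varies, these ranges cover all large $|k|$.
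\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{small}}]
Take $V$ as in Section \ref{secldt} and $\sigma=20b$. The frequencies of $V$ have modulus at most $2M^9$, and $\sum_k|\hat V(k)|\le C|a|\le CM^6$. Hence
\[
\|e^{-\Lambda}V\|_\sigma\le C\Lambda^{6b}\exp(\Lambda^{1/2}-\Lambda),
\]
which is less than $\epsilon$ for large $\Lambda$. By Theorems \ref{main} and \ref{loc}, the potential $e^{-\Lambda}V$ has the required properties.
\end{proof}

\end{document}
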